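\documentclass[a4paper,11pt]{article}
\usepackage[left=20mm,right=20mm,top=25mm,bottom=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,xcolor,framed}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\definecolor{shadecolor}{gray}{0.88}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Hs}{\mathbb{H}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\bc}{\beta_{\mathrm c}}
\newcommand{\Jc}{J_{\mathrm c}}
\newcommand{\fr}{\mathrm{f}}
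\newcommand{\dd}{\mathrm{d}}
\newcommand{\Sz}{S^{(3)}}
\newcommand{\Sx}{S^{(1)}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\Big\langle #1\Big\rangle}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}

\title{Mean-field behavior of the Ising interface profile\\ and absence of roughening for the quantum Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The Dobrushin boundary condition forces an interface between the two ordered phases of the Ising model. Jiang and Lang~\cite{JL} recently proved that, for $d\ge4$, this interface is rigid at every $\beta>\bc$. We determine the order of its profile near the critical point for the nearest-neighbor model in every dimension $d>4$: the magnetization at height $z\ge1$ is comparable to $\min\{z(\beta-\bc),(\beta-\bc)^{1/2}\}$, uniformly in $z$. The thickness of the interface therefore diverges as $(\beta-\bc)^{-1/2}$, in agreement with the theory of van der Waals. The proof takes the scheme of Kamijima and Sakai~\cite{KS}, which combines source switching, a differential inequality and an infrared bound, and applies it to the two halves of a single system. The same representation shows that the ground-state interface of the transverse-field Ising model in $d\ge3$ is rigid throughout the ordered phase.
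\end{abstract}

\tableofcontents

\section{Introduction and the main results}

\subsection{Introduction}

The Ising model is the standard microscopic model of phase coexistence. On $\Z^d$ with $d\ge2$, it has a critical inverse temperature $\bc$ above which there are two ordered phases, with magnetizations $\pm m_*$. For the nearest-neighbor model in dimensions $d>4$, the basic bulk quantities follow mean-field theory. The susceptibility is of order $(\bc-\beta)^{-1}$~\cite{A82,AG}, the spontaneous magnetization is of order $(\beta-\bc)^{1/2}$~\cite{ABF,AF}, and the critical two-point function is of order $|x|^{2-d}$~\cite{DP,FSS}.

Mean-field theory also describes the region where the two phases meet. According to van der Waals~\cite{vdW} and Cahn and Hilliard~\cite{CH}, the magnetization at height $z$ above a flat interface is
\begin{equation}\label{eq:vdW}
m(z)\approx m_*\tanh(2z/w),\qquad w\asymp(\beta-\bc)^{-1/2}.
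\end{equation}
The thickness $w$ is the total variation $2m_*$ divided by the largest slope, and $f\asymp g$ means that $f/g$ lies between two positive constants. This description ignores the wandering of the interface, which flattens the profile completely when $d=2$. It is nevertheless expected to be correct for short-range models when $d>4$.

The rigorous theory has been concerned with the prior question of whether the profile is nonzero, in which case the interface is called \textit{rigid}. Dobrushin~\cite{Dob} proved rigidity for $d\ge3$ and large $\beta$. Van Beijeren~\cite{vB} proved it whenever the $(d-1)$-dimensional model is ordered, a condition that fails near $\bc$. Very recently, Jiang and Lang~\cite{JL} proved rigidity for $d\ge4$ and all $\beta>\bc$. Their argument concludes by means of Bodineau's classification of the translation-invariant Gibbs states~\cite{Bod}, which is a qualitative statement. To our knowledge, the order of the profile as $\beta\downarrow\bc$ has not been determined in any dimension $d\ge3$. The bulk methods do not apply directly, since the boundary condition has both signs and destroys translation invariance.

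For the quantum Ising model in a transverse field, even rigidity is only partly understood. Fisher and Weeks~\cite{FW} and Fradkin~\cite{Fr} argued in 1983 that zero-point fluctuations never roughen an interface in three dimensions, whereas they are expected to do so in two (see \cite{Kr} for recent numerical work). Rigidity is known for small quantum perturbations~\cite{BCF}, and van Beijeren's argument extends to the quantum model. Neither approach reaches the quantum critical point.

In \cite{KS}, Kamijima and Sakai proved mean-field divergence of the quantum Ising susceptibility as the temperature is varied in a weak transverse field, building on \cite{AG,Bj,BG,CI}. They represent two replicas by Poisson bridges in space-time. Source switching and conditioning on a cluster then express correlations through the two-point function on the complement of that cluster. This leads to a differential inequality of the form $\partial\chi/\partial\beta\gtrsim\chi^2/(1+B)$, in which the bubble diagram $B$ is controlled by an infrared bound.

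We use this scheme to prove that the profile has the order predicted by \eqref{eq:vdW} for all $d>4$, and to prove the absence of quantum roughening. Our two replicas are the upper and lower halves of one system. Source switching removes the negative weights caused by the boundary condition. It shows that the reflection-even part of the spin field is a zero-field ferromagnet on the complement of a random cluster, whose density at height $z$ is at most $m_*m(z)$. If this density were much smaller than $\beta-\bc$ on a scale well above $(\beta-\bc)^{-1/2}$, the differential inequality would make the response of that ferromagnet larger than an infrared bound along the interface permits.

Several ingredients come from earlier work. The folded variables are those of \cite{L74,vB,MMS}. Folded random currents under the Dobrushin boundary condition are due to Aizenman and Graham (see \cite{A25}), and our upper bound uses an inequality for folded currents of Duminil-Copin and Panis~\cite{DP}. Infrared bounds were applied to height models of interfaces in \cite{BFL}.

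\subsection{The model under the Dobrushin boundary condition}

We write $x=(x_\parallel,x_d)\in\Z^{d-1}\times\Z$, $\theta x=(x_\parallel,-x_d)$ and $B_N=[-N,N]^d\cap\Z^d$. Let $\Sx_x$ and $\Sz_x$ be the Pauli matrices acting at $x$. For a box $\Lambda$, a coupling $J>0$, a transverse field $q\ge0$ and a boundary condition $\eta:\Z^d\to\{0,\pm1\}$, let
\begin{equation}
H_\Lambda^\eta=-J\sum_{\substack{\{x,y\}\subset\Lambda\\ x\sim y}}\Sz_x\Sz_y-J\sum_{\substack{x\in\Lambda,\ y\notin\Lambda\\ x\sim y}}\eta_y\Sz_x-q\sum_{x\in\Lambda}\Sx_x,\qquad
\av{A}_\Lambda^\eta=\frac{\Tr[Ae^{-\beta H_\Lambda^\eta}]}{\Tr[e^{-\beta H_\Lambda^\eta}]},
\end{equation}
where $x\sim y$ denotes nearest neighbors. When $q>0$ we allow $\beta=\infty$, meaning the expectation in the ground state of $H_\Lambda^\eta$, which is unique by the Perron--Frobenius theorem. When $q=0$ the model is classical, and we write $\sigma_x\in\{\pm1\}$ for $\Sz_x$.

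The superscripts $\fr$, $+$ and $\pm$ stand for $\eta\equiv0$, $\eta\equiv1$ and the Dobrushin boundary condition $\eta_y=\sgn(y_d)$, with $\sgn(0)=0$. The spontaneous magnetization and the \textit{interface profile} are
\begin{equation}
m_*=\lim_{N\uparrow\infty}\av{\Sz_o}_{B_N}^+,\qquad m(z)=\lim_{N\uparrow\infty}\av{\Sz_{(0,z)}}_{B_N}^\pm\quad(z\in\Z),
\end{equation}
where $o$ is the origin. By Lemma~\ref{lem:profile} below, $m$ is well defined, odd and nondecreasing, and its slope $\frac12(m(z+1)-m(z-1))$ is largest at $z=0$. The thickness of the interface is therefore
\begin{equation}
w=\frac{2m_*}{m(1)}.
\end{equation}
We set $\Jc(\beta,q)=\inf\{J:m_*>0\}$. In statements about the classical model alone, we take $J=1$ and set $\bc=\inf\{\beta:m_*>0\}$.

\subsection{Main results}

\begin{shaded}
\begin{theorem}[Mean-field behavior of the interface profile]\label{thm:MF}
Let $q=0$ and $d>4$. There are $t_0,c,C\in(0,\infty)$, depending only on $d$, such that for all $t=\beta-\bc\in(0,t_0]$ and all integers $z\ge1$,
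\begin{equation}\label{eq:MF}
c\min\{zt,\sqrt t\}\le m(z)\le C\min\{zt,\sqrt t\}.
\end{equation}
In particular, $m(z)\asymp m_*\tanh(z\sqrt{\beta-\bc})$ uniformly in $z\ge1$, and $w\asymp(\beta-\bc)^{-1/2}$.
\end{theorem}
\end{shaded}

The theorem needs no small parameter and holds down to the lattice scale. For instance, $m(1)$, which is an order parameter for the breaking of translation invariance, vanishes linearly in $\beta-\bc$. We do not prove that the rescaled profile converges to a hyperbolic tangent, and we obtain no rate for $d=4$.

\begin{shaded}
\begin{theorem}[Absence of quantum roughening]\label{thm:Q}
Suppose that either $d\ge3$, $\beta=\infty$ and $q>0$, or $d\ge4$, $\beta<\infty$ and $q\ge0$. If $J>\Jc(\beta,q)$, then $m(z)>0$ for all $z\ge1$. Consequently, no limit point of the states $\av{\cdot}_{B_N}^\pm$ is translation invariant.
\end{theorem}
\end{shaded}

The range of $J$ is optimal up to its endpoint, since $m\equiv0$ for $J<\Jc(\beta,q)$. The case $q=0$ is the result of Jiang and Lang~\cite{JL}; the new content is the case $q>0$. The proof does not require a classification of translation-invariant states.

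The Dobrushin boundary condition is often defined with $\eta_y=+1$ on the plane $y_d=0$. By the FKG inequality and Lemma~\ref{lem:profile}, every limit state for that convention has magnetization between $m(z)$ and $m(z+1)$ at height $z$. Both theorems therefore hold for it as well.

\subsection{Organization}

In Section~\ref{s:MF}, we reduce Theorem~\ref{thm:MF} to a monotonicity lemma and three propositions. In Section~\ref{s:SGR}, we fold the space-time representation along the interface, prove the lemma, and derive the source-switching identities. The three propositions are proved in Section~\ref{s:props}, and Theorem~\ref{thm:Q} is proved in Section~\ref{s:Q}.

\section{Mean-field behavior of the interface profile}\label{s:MF}

Except in Lemma~\ref{lem:profile}, this section concerns the classical model in $d>4$. The constants $c,C,C_0,C_1$ depend only on $d$, and the first two may change from line to line.

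\subsection{Known results for the bulk}

For $S\subset\Z^d$, let $G_S(x,y)=\av{\sigma_x\sigma_y}_S^\fr$, with the convention that it vanishes unless $x,y\in S$. For infinite $S$, it is defined as an increasing limit. Let $\chi_S(x)=\sum_yG_S(x,y)$, $G=G_{\Z^d}$ and $\chi(\beta)=\chi_{\Z^d}(o)$. We write $\mathcal E(k)=2\sum_j(1-\cos k_j)$ for any number of variables, and $\av{X;Y}=\av{XY}-\av X\av Y$. Besides the Griffiths and FKG inequalities, we use the following results.

\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} \textit{Critical exponents} \cite{A82,ABF,AF}. We have $m_*\asymp(\beta-\bc)^{1/2}$ for $\bc<\beta\le\bc+1$, and $\chi(\beta)\le C/(\bc-\beta)$ for $\beta<\bc$.

\item\label{K2} \textit{Infrared bound} \cite{FSS}. Any infinite-volume limit of the torus two-point function is the sum of a nonnegative constant and a function whose Fourier transform lies in $[0,1/(\beta\mathcal E(k))]$. For $\beta<\bc$, we have $0\le\hat G(k)\le1/(\beta\mathcal E(k))$ and $G(o,x)\le C|x|^{2-d}$ (see, e.g., \cite{DP}).

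\item\label{K3} \textit{Critical susceptibility of a free box.} At $\beta=\bc$, we have $\sum_{x\in B_r}\chi_{B_r}(x)\ge cr^{d+2}$ for $r\ge1$. This follows from \cite[Theorem~1]{CJN}, whose hypothesis $G(o,x)\asymp|x|^{2-d}$ is proved for $d>4$ in \cite{DP}.

\item\label{K4} \textit{Aizenman--Graham inequality} \cite{AG} (see also \cite[Lemma~4.1]{KS}). We need it only in the following weakened form. For finite $S$ and $w,x,y,z\in S$,
\begin{align*}
\av{\sigma_w\sigma_x;\sigma_y\sigma_z}_S^\fr&\ge G_S(w,y)G_S(x,z)+G_S(w,z)G_S(x,y)\\
&\quad-2G_S(w,x)\big(G_S(w,y)G_S(w,z)+G_S(x,y)G_S(x,z)\big)\\
&\quad-2\beta\sum_{(u,v)\in S^2:\,u\sim v}G_S(y,v)G_S(z,v)\av{\sigma_w\sigma_x;\sigma_u\sigma_v}_S^\fr.
\end{align*}
\end{enumerate}

\subsection{Proof of the mean-field behavior of the profile}

The first statement allows us to pass from one large scale to all other scales.

\begin{shaded}
\begin{lemma}\label{lem:profile}
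For all $d\ge2$ and all admissible $\beta,J,q$, we have $\av{\Sz_x}_\Lambda^\pm\to m(x_d)$ as $\Lambda\uparrow\Z^d$ along $\theta$-symmetric boxes. The function $m$ is odd, nondecreasing and bounded by $m_*$, and
\begin{equation}\label{eq:slope}
m(z+k)-m(z-k)\le2m(k)\qquad(z\in\Z,\ k\ge1).
\end{equation}
In particular, $m(jk)\le jm(k)$ for all $j,k\ge1$.
\end{lemma}
\end{shaded}

The next two statements bound the same exponential moment from opposite sides.

\begin{shaded}
\begin{proposition}[Infrared bound under the Dobrushin boundary condition]\label{prp:IR}
There is a $C_1$ such that, for $\beta\ge\bc$, $1\le\ell<N$ and $h\ge0$,
\begin{equation}\label{eq:IR}
\log\Av{\exp\Big(h\sum_{x\in B_\ell}\sigma_x\Big)}_{B_N}^\pm\le C_1\ell^{d+2}h^2+2(2\ell+1)^{d-1}h\max_{x\in B_{\ell+1}}\av{\sigma_x}_{B_N}^\pm.
\end{equation}
\end{proposition}

\begin{proposition}[A flat profile forces a large response]\label{prp:resp}
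For every $A\ge1$ there are $a,R,r_0\in(0,\infty)$, depending only on $A$ and $d$, with the following property. Let $r\ge r_0$, $\beta\ge\bc+Rr^{-2}$ and $N>3r$, and suppose that
\begin{equation}\label{eq:flat}
\av{\sigma_v}_{B_N}^+\av{\sigma_v}_{B_N}^\pm\le ar^{-2}\qquad(v\in B_{3r}).
\end{equation}
Then, for $h=ar^{-3}$,
\begin{equation}\label{eq:resp}
\log\Av{\exp\Big(h\sum_{x\in B_{3r}}\sigma_x\Big)}_{B_N}^\pm\ge Ar^{d+2}h^2.
\end{equation}
\end{proposition}
\end{shaded}

The upper bound on the profile comes from a comparison with a subcritical model.

\begin{shaded}
\begin{proposition}\label{prp:upper}
For $\bc/2\le\beta'<\bc<\beta$ and $z\ge1$, the profile at $\beta$ satisfies
\begin{equation}
m(z)\le Cz\,(\beta-\beta')\,m_*\sqrt{\chi(\beta')}.
\end{equation}
\end{proposition}
\end{shaded}

\begin{proof}[Proof of Theorem~\ref{thm:MF}]
Proposition~\ref{prp:upper} with $\beta'=\bc-t$ and \ref{K1} give $m(z)\le Czt$. Also $m(z)\le m_*\le C\sqrt t$. This proves the upper bound.

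For the lower bound, let $A=3^{d+2}C_1+1$, take $a,R,r_0$ from Proposition~\ref{prp:resp}, and set $r=\lceil\sqrt{R/t}\,\rceil$. By \ref{K1}, we can choose $t_0$ so small that $r\ge r_0$ and $2\cdot7^{d-1}m_*<a$ for all $t\le t_0$. We claim that
\begin{equation}\label{eq:claim}
m_*\,m(3r)\ge ar^{-2}.
\end{equation}
If not, then \eqref{eq:flat} holds for all large $N$, by Lemma~\ref{lem:profile}. Comparing \eqref{eq:resp} with \eqref{eq:IR} for $\ell=3r$ and letting $N\uparrow\infty$, we obtain $r^{d+2}h^2\le2(7r)^{d-1}hm_*$ with $h=ar^{-3}$. This says $a\le2\cdot7^{d-1}m_*$, contrary to the choice of $t_0$.

By \eqref{eq:claim} and \ref{K1}, we have $m(z)\ge m(3r)\ge c\sqrt t$ for $z\ge3r$. For $1\le z<3r$, let $j=\lceil3r/z\rceil\le6r/z$. Then $m(z)\ge m(jz)/j\ge czt$ by Lemma~\ref{lem:profile}. This proves \eqref{eq:MF}, and the remaining assertions follow from it and \ref{K1}.
\end{proof}

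\section{Folded representation and the source switching}\label{s:SGR}

\subsection{Space-time representation and folding}\label{ss:fold}

We use the space-time representation with discrete time, keeping all estimates uniform in the mesh. Let $\beta<\infty$, $q>0$ and $\delta=\beta/n$. Consider the classical Ising model on $(\Z/n\Z)\times\Lambda$ with coupling $\delta J$ on spatial edges and $\frac12\log\coth(\delta q)$ on temporal edges, and with all longitudinal fields multiplied by $\delta$. By the Lie--Trotter formula, its correlations converge as $n\uparrow\infty$ to the imaginary-time correlations of the operators $\Sz_x$. Correlation inequalities therefore pass to the quantum model. They then pass to $\beta=\infty$ by letting $\beta\uparrow\infty$ with $\Lambda$ fixed. For $q=0$, we take $n=1$ and omit the temporal edges.

When $\Lambda$ is $\theta$-symmetric, these models have the following structure.

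\begin{shaded}
\begin{definition}
A \textit{mirror system} consists of a finite graph with vertex set $V=V_+\sqcup P\sqcup V_-$, an involutive automorphism $\theta$, and an Ising weight $\exp(\sum_{uv}K_{uv}\sigma_u\sigma_v+\sum_xh_x\sigma_x)$, such that
\begin{enumerate}[(i)]
\item $\theta$ fixes $P$ pointwise and exchanges $V_+$ with $V_-$, and no edge joins $V_+$ to $V_-$;
\item the couplings $K$ are nonnegative and $\theta$-invariant;
\item $h_x\ge|h_{\theta x}|$ for all $x\in V_+\cup P$.
\end{enumerate}
The even and odd parts of the spin field are $\varphi_x=\frac12(\sigma_x+\sigma_{\theta x})$ for $x\in V$ and $\psi_x=\frac12(\sigma_x-\sigma_{\theta x})$ for $x\in V_+$.
\end{definition}
\end{shaded}

For a $\theta$-invariant $W\subset V$, let $\av{\cdot}_W^\pm$ be obtained by replacing the spins outside $W$ with $+1$, $0$ and $-1$ on $V_+$, $P$ and $V_-$, respectively. The following comparison is a form of the inequalities in \cite{L74,vB,MMS}.

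\begin{shaded}
\begin{lemma}\label{lem:compare}
In a mirror system, every monomial $\Psi$ in $\psi$ and every monomial $\Phi$ in $\varphi$ satisfy $\av\Psi\le\av\Psi_W^\pm$ and $\av\Phi\ge\av\Phi_W^\pm$.
\end{lemma}
\end{shaded}

\begin{proof}
An edge $uv\subset V_+$ and its image contribute $2K_{uv}(\varphi_u\varphi_v+\psi_u\psi_v)$ to the exponent. Edges that meet $P$ contribute only terms $\varphi_u\varphi_v$. The fields acting on $\varphi$ and $\psi$ are nonnegative by (iii). Given $U=\{x\in V_+:\psi_x\ne0\}$, the fields $\psi$ and $\varphi$ are thus independent Ising ferromagnets on $U$ and $(V_+\setminus U)\cup P$, respectively.

By the Griffiths inequalities, the factor by which the partition function of a ferromagnet grows when a given site is added is increasing in the set of sites already present. Hence the law of $U$ satisfies the FKG lattice condition. Moreover, the conditional mean of $\Psi$ is increasing in $U$, and that of $\Phi$ is decreasing. The FKG and Griffiths inequalities now give
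\[
\av{\Psi;\Psi'}\ge0,\qquad\av{\Phi;\Phi'}\ge0,\qquad\av{\Psi;\Phi}\le0
\]
for all such monomials. To pass from $\av\cdot$ to $\av\cdot_W^\pm$, we raise the field acting on $\psi$ to infinity on $V_+\setminus W$ and lower the couplings between $P\setminus W$ and $W$ to zero. Both operations increase $\av\Psi$ and decrease $\av\Phi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:profile}]
The state $\av\cdot_\Lambda^\pm$ is invariant under $\theta$ combined with a global spin flip. Thus $\av{\sigma_x}_\Lambda^\pm$ is odd in $x_d$ and equals $\av{\psi_x}_\Lambda^\pm$ when $x_d>0$. By Lemma~\ref{lem:compare}, the latter decreases in $\Lambda$. The limit therefore exists and does not depend on $x_\parallel$.

The FKG inequality gives $m\le m_*$. It also shows that the state increases when the box and its boundary condition are moved down by one layer. Hence $m$ is nondecreasing.

To prove \eqref{eq:slope}, we may assume $z\ge0$. Let $k\le N'<N-z$. Consider the box $[-N,N]^{d-1}\times[-N,N+2z]$ with boundary condition $\sgn(y_d)$ and an additional field $\lambda>0$ on the layers $x_d>N$. This is a mirror system for the reflection in the plane $x_d=z$. Applying Lemma~\ref{lem:compare} with $W=B_{N'}+(0,z)$ and letting $\lambda\uparrow\infty$, we obtain
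\[
\av{\sigma_{(0,z+k)}-\sigma_{(0,z-k)}}_{B_N}^\pm\le2\av{\sigma_{(0,k)}}_{B_{N'}}^\pm.
\]
We pass to the quantum model if $q>0$, and then let $N\uparrow\infty$ and $N'\uparrow\infty$. The last assertion follows from \eqref{eq:slope} by induction from $j-1$ to $j+1$, since $m(0)=0$.
\end{proof}

\subsection{Source switching between the two halves}\label{ss:switch}

Consider a mirror system whose field is odd, i.e., $h_{\theta x}=-h_x$. We add a vertex $\gh$, joined to each $x\in V_+$ by an edge with coupling $h_x$. Let $E_+$ be the set of edges that have an endpoint in $V_+$. The two replicas are
\[
\sigma^1_x=\sigma_x,\quad\sigma^2_x=\sigma_{\theta x}\quad(x\in V_+\cup P),\qquad\sigma^1_\gh=1,\quad\sigma^2_\gh=-1.
\]
With $\sigma_e=\sigma_u\sigma_v$ for $e=uv$, the Ising weight is the sum over $\xi\in\{0,1,\dots\}^{E_+}$ of
\begin{equation}\label{eq:W}
\mathcal W(\sigma,\xi)=\exp\Big(\sum_{e\subset P}K_e\sigma_e\Big)\prod_{e\in E_+}\frac{K_e^{\xi_e}}{\xi_e!}\,(\sigma^1_e+\sigma^2_e)^{\xi_e}.
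\end{equation}
Here $\xi_e$ is the total number of bridges that the two replicas place on $e$. Two vertices are \textit{connected} if they are joined by a path of edges with $\xi_e>0$. Let $\Cc$ and $\Dc$ be the sets of vertices of $V_+$ connected to $\gh$ and to $P$, respectively.

For a function $F(\sigma,\xi)$, we write $[F]=\sum_{\sigma,\xi}\mathcal WF/\sum_{\sigma,\xi}\mathcal W$. If $F$ depends only on $\sigma$, then $[F]=\av F$. If it depends only on $\xi$, we write $\E[F]$ instead, and use $\Prob$ for indicators. For $D\subset V_+$, let $M_D(x)$ be the magnetization of the ferromagnet on $V_+\setminus D$ in the field $h$, with $M_D=0$ on $D$. As before, $\av\cdot_S^\fr$ and $G_S$ refer to the zero-field model on $S$.

\begin{shaded}
\begin{lemma}[Folded source switching]\label{lem:switch}
$\Prob$ is a probability measure, under which $\gh$ is not connected to $P$. The following hold for $x,u,v\in V_+$.
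\begin{enumerate}[(a)]
\item Let $S=V\setminus(\Cc\cup\theta\Cc)$. For every function $F$, we have $\av{F(\varphi)}=\E\big[\av{F(\varphi)}_S^\fr\big]$, where $\varphi=0$ outside $S$ on the right-hand side.
\item We have $\av{\sigma_x}=\E[M_\Dc(x)]$ and $\Prob(x\in\Cc)=\E[M_\Dc(x)^2]$. If $uv$ is an edge, then
\begin{equation}\label{eq:bridge}
\E\big[\xi_{uv}\ind{u\in\Cc}\big]=2K_{uv}\,\E[M_\Dc(u)M_\Dc(v)].
\end{equation}
\item Let $h\equiv0$ and $G_V^-(x,u)=G_V(x,u)-G_V(x,\theta u)$. Then $G_V^-(x,u)=\E[G_{V_+\setminus\Dc}(x,u)]$ and $\Prob(v\in\Dc)=G_V(v,\theta v)$. Moreover,
\begin{equation}\label{eq:DP}
\E\big[G_{V_+\setminus\Dc}(x,u)\ind{v\in\Dc}\big]\le G_V^-(x,u)\,G_V(v,\theta v).
\end{equation}
\end{enumerate}
\end{lemma}
\end{shaded}

Inequality \eqref{eq:DP} is the one we borrow from \cite{DP}. We carry out the switching in the spin variables, where it is shortest.

\begin{proof}
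Let $\rho=\sigma^1\sigma^2$, so that $\rho=1$ on $P$ and $\rho_\gh=-1$. For $e=uv$,
\begin{equation}\label{eq:switch}
\sigma^1_e+\sigma^2_e=2\sigma^1_e\,\ind{\rho_u=\rho_v}.
\end{equation}
Hence $\mathcal W=0$ unless $\rho$ is constant on each cluster. In particular, $\gh$ is not connected to $P$, and $\varphi=0$ on $\Cc$ and $\psi=0$ on $\Dc$ whenever $\mathcal W\ne0$.

For fixed $\xi$ and $\rho$, both $\mathcal W$ and $\psi_x=\sigma^1_x\ind{\rho_x=-1}$ are polynomials in $\sigma^1$ with nonnegative coefficients. Therefore
\begin{equation}\label{eq:pos}
\sum_\sigma\mathcal W(\sigma,\xi)\ge0,\qquad\sum_\sigma\mathcal W(\sigma,\xi)\,\psi_x\psi_u\ge0,
\end{equation}
and $\Prob$ is a probability measure. Flipping $\sigma^2$ on a cluster that avoids $P\cup\{\gh\}$ does not change $\mathcal W$. Thus, for any function $f$ of $\xi$,
\begin{equation}\label{eq:rho}
[\rho_xf]=\E\big[(\ind{x\in\Dc}-\ind{x\in\Cc})f\big].
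\end{equation}

(a) The event $\{\Cc=C\}$ constrains the edges within $C\cup\{\gh\}$ and forces $\xi=0$ on the edges leaving this set. Summing over $\xi$ on all other edges restores the zero-field Ising weight on $V\setminus(C\cup\theta C)$. The sum over the spins then factorizes, and $[F(\varphi)\ind{\Cc=C}]=\Prob(\Cc=C)\av{F(\varphi)}^\fr_{V\setminus(C\cup\theta C)}$.

(b) We condition on $\Dc=D$ in the same way. On $V_+\setminus D$, the replicas become independent Ising models in the fields $h$ and $-h$. This gives $\av{\sigma_x}=\av{\psi_x}=\E[M_\Dc(x)]$. By \eqref{eq:rho}, it also gives $\Prob(x\in\Cc)=-[\rho_x\ind{x\notin\Dc}]=\E[M_\Dc(x)^2]$.

Similarly, the left-hand side of \eqref{eq:bridge} equals $-[\xi_{uv}\rho_u\ind{u,v\notin\Dc}]$. In the sum over $\xi_{uv}$, the factor $\xi_{uv}$ may be replaced by $K_{uv}(\sigma^1_{uv}+\sigma^2_{uv})$; this is the Mecke equation for a single Poisson variable. Since $(\sigma^1_{uv}+\sigma^2_{uv})\rho_u=\sigma^2_u\sigma^1_v+\sigma^1_u\sigma^2_v$, we obtain \eqref{eq:bridge}.

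(c) Conditioning on $\Dc$ gives $G_V^-(x,u)=2\av{\psi_x\psi_u}=\E[G_{V_+\setminus\Dc}(x,u)]$, and \eqref{eq:rho} gives $\Prob(v\in\Dc)=\av{\rho_v}=G_V(v,\theta v)$. The left-hand side of \eqref{eq:DP} likewise equals $2[\psi_x\psi_u\ind{v\in\Dc}]$.

We decompose this according to the cluster $Q$ of $x$. Only clusters that avoid $P$ contribute, since $\psi_x=0$ otherwise. They must contain $u$, as one sees by flipping both replicas on $Q$. Given $Q$, the remaining variables form the folded representation of $V'=V\setminus(Q\cup\theta Q)$. The indicator of $\{v\in\Dc\}$ therefore yields the factor $G_{V'}(v,\theta v)\le G_V(v,\theta v)$. Without this factor, the contributions of the sets $Q$ are nonnegative by \eqref{eq:pos}, and they add up to $G_V^-(x,u)$.
\end{proof}

We also need a known form of the Simon--Lieb inequality~\cite{Si,Li}.

\begin{shaded}
\begin{lemma}\label{lem:SL}
Let $G^K$ and $G^{K'}$ be the zero-field two-point functions on a finite graph with couplings $K\ge K'\ge0$. Then, with the sum running over ordered pairs,
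\begin{equation}
G^K(x,y)\le G^{K'}(x,y)+\sum_{(u,v)}G^{K'}(x,u)\,(K_{uv}-K'_{uv})\,G^K(v,y).
\end{equation}
\end{lemma}
\end{shaded}

\begin{proof}
Give a bridge configuration $\zeta$ the weight $\prod_eK_e^{\zeta_e}/\zeta_e!$, and let $Z_K(A)$ be the total weight of those whose set of odd-degree vertices (sources) is $A$. Then $G^K(x,y)=Z_K(x\triangle y)/Z_K(\varnothing)$, where $x\triangle y=\{x\}\triangle\{y\}$. In the product $Z_K(x\triangle y)Z_{K'}(\varnothing)$, split the first configuration as $\zeta^1+\zeta^2$, with couplings $K'$ and $K-K'$, and call the second one $\zeta'$.

The switching lemma \cite[Lemma~2.2]{ADS} states that, on the event that $x$ and $u$ are connected in $\zeta^1+\zeta'$, both source sets may be replaced by their symmetric differences with $x\triangle u$. The event that $x$ and $y$ are so connected thus contributes $Z_K(\varnothing)Z_{K'}(x\triangle y)$. On its complement, $\zeta^2$ has a bridge $uv$ such that $x$ and $u$ are connected in $\zeta^1+\zeta'$. Removing this bridge and switching along $x\triangle u$ bounds the contribution of $(u,v)$ by $(K_{uv}-K'_{uv})Z_K(v\triangle y)Z_{K'}(x\triangle u)$.
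\end{proof}

Let $U\subset S\subset\Z^d$ be finite. Removing the edges that meet $U$ and summing over $y$, we obtain
\begin{equation}\label{eq:remove}
\chi_S(x)\le\ind{x\in U}\chi_S(x)+\chi_{S\setminus U}(x)+\beta\sum_{(u,v):\,u\sim v}G_{S\setminus U}(x,u)\,\ind{v\in U}\,\chi_S(v).
\end{equation}

\section{Proof of the three bounds}\label{s:props}

\subsection{Infrared bound along the interface}

We compare $B_N$ with a horizontally periodic slab. Gaussian domination then controls every horizontal Fourier mode except the constant one, which describes a vertical translation of the whole interface. To control that mode, we add a weak field proportional to the height. Adding a constant to such a field amounts to a vertical shift, so its effect can be bounded.

The next lemma is used again in Section~\ref{s:Q}, so we allow $q\ge0$ and any $J>0$. Let $\beta<\infty$, $1\le\ell<N$ and $\varepsilon>0$. Let $\T=(\Z/L\Z)^{d-1}$ with $L\ge2N+4$ even. We denote by $\av\cdot_L$ and $\mathbf P_L$ the space-time model on $\T\times[-N,N]$ with plus spins above, minus spins below, and the term $-\varepsilon\sum_xx_d\Sz_x$ added to the Hamiltonian. Let $\av\cdot_{B_N,\varepsilon}^\pm$ include the same term. By Lemma~\ref{lem:compare},
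\begin{equation}\label{eq:slabcompare}
\av\Phi_{B_N,\varepsilon}^\pm\le\av\Phi_L,\qquad\av\Psi_L\le\av\Psi_{B_N,\varepsilon}^\pm.
\end{equation}
For $f:\T\to\mathbb R$, we define
\begin{equation}
Y(f)=\frac1n\sum_{j\in\Z/n\Z}\ \sum_{x:\,|x_d|\le\ell}f(x_\parallel)\,\sigma_{(j,x)},\qquad\bar Y=\frac{Y(1)}{|\T|}.
\end{equation}
Replacing $\sigma$ by $\varphi$ does not change $Y(f)$. We omit the time index in one-point functions.

\begin{shaded}
\begin{lemma}\label{lem:slab}
Let $\Delta$ be the Laplacian on $\T$, and let $\mu=\av{\sigma_{(0,\ell)}+\sigma_{(0,\ell+1)}}_{B_N,\varepsilon}^\pm$. For $\sum f=0$ and $\gamma>0$,
\begin{align}
\log\av{e^{Y(f)}}_L&\le\frac{2\ell+1}{2\beta J}\,\big(f,(-\Delta)^{-1}f\big),\label{eq:GD}\\
\mathbf P_L\big(|\bar Y|>\mu+\gamma\big)&\le2e^{-\beta\varepsilon\gamma|\T|}.\label{eq:zero}
\end{align}
\end{lemma}
\end{shaded}

\begin{proof}
Regard all spins with a given $x_\parallel$ as one vector spin. Every such vector has the same a priori measure, and neighboring vectors interact through $\delta J$ times their inner product. Gaussian domination~\cite{FSS} holds for any a priori measure. It states that $\log\av{e^{(g,\sigma)}}_L\le(g,(-\Delta)^{-1}g)/(2\delta J)$ if each component of $g$ sums to zero over $\T$. Taking $n(2\ell+1)$ components equal to $f/n$ and the rest zero gives \eqref{eq:GD}.

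Tilting by $e^{\beta\varepsilon Y(1)}$ adds the field $\varepsilon$ on the layers $|x_d|\le\ell$. By the FKG inequality, the tilted state lies below the state with field $\varepsilon(x_d+1)$ on all layers. After an upward shift by one layer, the latter has field $\varepsilon x_d$ on the layers $-N+1,\dots,N+1$, and so lies below $\av\cdot_L$. The tilted mean of $\sigma_{(0,z)}$ is therefore at most $\av{\sigma_{(0,z+1)}}_L$. By convexity of the logarithmic moment generating function,
\[
\log\av{e^{\beta\varepsilon Y(1)}}_L\le\beta\varepsilon|\T|\sum_{|z|\le\ell}\av{\sigma_{(0,z+1)}}_L=\beta\varepsilon|\T|\,\av{\sigma_{(0,\ell)}+\sigma_{(0,\ell+1)}}_L\le\beta\varepsilon|\T|\mu,
\]
where we used oddness in $z$ and \eqref{eq:slabcompare}. Markov's inequality and the symmetry of the law of $\bar Y$ give \eqref{eq:zero}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:IR}]
Let $f$ equal $h$ on $[-\ell,\ell]^{d-1}$ and $0$ elsewhere. Let $s=\sum f=(2\ell+1)^{d-1}h$ and $f_0=f-s/|\T|$. Then $Y(f)=Y(f_0)+s\bar Y$, and $e^{Y(f)}$ is a power series in $\varphi$ with nonnegative coefficients. By \eqref{eq:slabcompare}, the Schwarz inequality and \eqref{eq:GD},
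\[
\log\av{e^{Y(f)}}_{B_N,\varepsilon}^\pm\le\frac{2\ell+1}\beta\,\frac1{|\T|}\sum_{k\ne0}\frac{|\hat f(k)|^2}{\mathcal E(k)}+\frac12\log\av{e^{2s\bar Y}}_L.
\]
As $L\uparrow\infty$, the normalized sum over $k$ converges to the quadratic form of the Green function of $\Z^{d-1}$ at $f$, which is at most $Ch^2\ell^{d+1}$. The last term has limit superior at most $s\mu$, by \eqref{eq:zero} and $|\bar Y|\le2\ell+1$. Letting $\varepsilon\downarrow0$ with $N$ fixed yields \eqref{eq:IR}.
\end{proof}

\subsection{The differential inequality and the response off the cluster}

We first show that raising $\beta$ by order $r^{-2}$ above $\bc$ makes the susceptibility of the free box $B_r$ as large a multiple of $r^2$ as we wish.

\begin{shaded}
\begin{lemma}\label{lem:box}
For every $A\ge1$ there are $R>0$ and $r_0\ge\sqrt R$ such that, for each $r\ge r_0$, we have $\max_x\chi_{B_r}(x)=Ar^2$ at some inverse temperature $\beta_1\le\bc+Rr^{-2}$.
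\end{lemma}
\end{shaded}

\begin{proof}
The maximum is continuous in $\beta$ and equals $1$ at $\beta=0$. If the conclusion fails for some $r\ge\sqrt R$, then $\max_x\chi_{B_r}(x)<Ar^2$ for all $\beta=\bc+sr^{-2}$ with $0<s\le R$. We assume this and derive a contradiction.

We begin with the bubble diagram $\mathsf B=\max_x\sum_yG_{B_r}(x,y)^2$. A torus limit of the two-point function dominates $G_{B_r}$. It is dominated by the plus two-point function, which tends to $m_*^2$ at infinity. By \ref{K2} and $d>4$, it follows that $G_{B_r}(x,y)\le m_*^2+g(y-x)$ with $\|g\|_2\le C$. Hence $\mathsf B\le m_*^2Ar^2+C\sqrt{\mathsf B}$, and \ref{K1} gives
\begin{equation}\label{eq:bubble}
\mathsf B\le C(1+As).
\end{equation}

Let $\Xi=|B_r|^{-1}\sum_x\chi_{B_r}(x)$. We sum \ref{K4} over $w,x\in B_r$ and over the edges $yz$ of $B_r$. Since $\sum_{yz}G_{B_r}(y,v)G_{B_r}(z,v)\le d\mathsf B$, we obtain
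\[
(1+C\mathsf B)\frac{\partial\Xi}{\partial\beta}\ge\frac2{|B_r|}\sum_{yz}\chi_{B_r}(y)\chi_{B_r}(z)-C\mathsf B\,\Xi.
\]
For $y\sim z$, the Griffiths inequalities give $\chi_{B_r}(z)\ge\tanh(\beta)\chi_{B_r}(y)$. By the Schwarz inequality, the first term on the right is thus at least $c\,\Xi^2$. Also $\Xi\ge cr^2$ by \ref{K3}. In view of \eqref{eq:bubble}, the subtracted term is at most half of $c\,\Xi^2$ once $r\ge r_0(A,R)$. For such $r$,
\begin{equation}\label{eq:diffineq}
\frac{\partial\Xi}{\partial\beta}\ge\frac{c\,\Xi^2}{1+As}.
\end{equation}
Integrating the derivative of $1/\Xi$ and using \ref{K3} again, we find
\[
C\ge\frac{r^2}{\Xi(\bc)}\ge c\int_0^R\frac{\dd s}{1+As}=\frac cA\log(1+AR).
\]
The constants do not depend on $A$ or $R$, so this is false for $R$ sufficiently large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:resp}]
Take $R$, $r_0$ and $\beta_1$ from Lemma~\ref{lem:box}, so that $\beta_1\le\min\{\beta,\bc+1\}$. Set
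\[
\bar\chi=Ar^2,\qquad C_0=1+2d(\bc+1),\qquad a=\frac1{4C_0A^2}.
\]
We apply Lemma~\ref{lem:switch} to $\av\cdot_{B_N}^\pm$ at $\beta$, with $S=B_N\setminus(\Cc\cup\theta\Cc)$. The Griffiths inequalities give $0\le M_\Dc(v)\le\av{\sigma_v}_{B_N}^+$. Part (b) and the hypothesis \eqref{eq:flat} therefore imply
\begin{equation}\label{eq:sparse}
\Prob(v\notin S)\le ar^{-2}\qquad(v\in B_{3r}).
\end{equation}

Fix $x\in B_r$. There is a translate $B'\subset B_{3r}$ of $B_r$ such that $\chi_{B'}(x)=\max_v\chi_{B'}(v)=\bar\chi$ at $\beta_1$. From now on, susceptibilities are taken at $\beta_1$. If $U\subset B'$ is any random set that contains each site with probability at most $p$, then \eqref{eq:remove} gives
\begin{equation}\label{eq:dilute}
\E\big[\chi_{B'\setminus U}(x)\big]\ge\bar\chi-p\bar\chi-2d\beta_1p\bar\chi^2\ge\bar\chi\,(1-C_0p\bar\chi).
\end{equation}

For $0\le\lambda\le h$, let $\mathsf m_\lambda^x(v)$ be the magnetization at $v$ of the model on $B'\cap S$ with coupling $\beta_1$ and the extra weight $e^{\lambda\sum\sigma}$. We set it to $0$ for $v\notin S$. Given $S$, join two copies of $B'\cap S$ to a single new vertex by edges with coupling $\lambda$. This is a zero-field mirror system in which $P$ is one point. Lemma~\ref{lem:switch}(c) provides a random set $\Dc'$ such that
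\[
\frac{\partial\mathsf m_\lambda^x(v)}{\partial\lambda}=\E\big[\chi_{(B'\cap S)\setminus\Dc'}(v)\,\big|\,S\big],\qquad\Prob(v\in\Dc'\mid S)=\mathsf m_\lambda^x(v)^2.
\]
The first identity shows that $\mathsf m_\lambda^x(v)\le h\bar\chi$. By the second identity and \eqref{eq:sparse}, we may apply \eqref{eq:dilute} to $U=(B'\setminus S)\cup\Dc'$ with $p=ar^{-2}+h^2\bar\chi^2$. Since $C_0p\bar\chi=C_0(Aa+A^3a^2)\le\frac12$, integration in $\lambda$ yields
\begin{equation}\label{eq:linear}
\E[\mathsf m_\lambda^x(x)]\ge\tfrac12\lambda\bar\chi\qquad(0\le\lambda\le h).
\end{equation}

Now consider the model on $S$ with coupling $\beta$ and field $\lambda$ on $B_{3r}\cap S$. By the Griffiths inequalities, its magnetization is nonnegative everywhere and at least $\mathsf m_\lambda^x(x)$ at each $x\in B_r$. Lemma~\ref{lem:switch}(a), Jensen's inequality and \eqref{eq:linear} give
\[
\log\Av{e^{h\sum_{B_{3r}}\sigma}}_{B_N}^\pm\ge\E\Big[\log\Av{e^{h\sum_{B_{3r}\cap S}\sigma}}_S^\fr\Big]\ge\int_0^h\sum_{x\in B_r}\E[\mathsf m_\lambda^x(x)]\,\dd\lambda\ge\frac{|B_r|}4\,\bar\chi h^2.
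\]
Since $|B_r|\ge4r^d$, this proves \eqref{eq:resp}.
\end{proof}

\subsection{Upper bound on the profile}

Let $\Hs_R=\{x\in\Z^d:x_d>R\}$.

\begin{shaded}
\begin{lemma}\label{lem:half}
At any inverse temperature $\beta'\in[\bc/2,\bc)$, we have $\chi_{\Hs_0}(x)\le Cx_d\sqrt{\chi(\beta')}$ for all $x\in\Hs_0$.
\end{lemma}
\end{shaded}

\begin{proof}
All quantities are taken at $\beta'$. Let $z=x_d\ge1$, $G^-(x,y)=G(x,y)-G(x,\theta y)$ and $p(j)=\sum_{y:\,y_d=j}G(o,y)$. By \ref{K2}, the one-dimensional Fourier transform of $p$ satisfies $0\le\hat p(k)\le\min\{\chi,Ck^{-2}\}$. Hence $p(j)\le C\sqrt\chi$ for all $j$, and
\begin{equation}\label{eq:Gminus1}
\sum_{y\in\Hs_0}G^-(x,y)=\sum_{i=-z}^{z-1}p(i)\le Cz\sqrt\chi.
\end{equation}
Using $|\sin zk|\le z|k|$ and $|\sin jk|\le\sqrt{j|k|}$, we also have, for $j\ge1$,
\begin{equation}\label{eq:Gminus2}
\sum_{y:\,y_d=j}G^-(x,y)=p(z-j)-p(z+j)=\frac1\pi\int_{-\pi}^\pi\sin(zk)\sin(jk)\,\hat p(k)\,\dd k\le Cz\sqrt j.
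\end{equation}

Let $R\ge1$ be an integer and $\alpha=\sup_{v\in\Hs_R}\chi_{\Hs_R}(v)/v_d$, which is at most $\chi<\infty$. Consider the folded representation of the zero-field model on $B_N$. For $x\in\Hs_R$, we apply \eqref{eq:remove} with $S=B_N\cap\Hs_R$ and $U=S\cap\Dc$, and use $G_{S\setminus U}\le G_{V_+\setminus\Dc}$. We then take expectations by Lemma~\ref{lem:switch}(c) and let $N\uparrow\infty$, which is justified because $G$ is summable. The result is
\[
\chi_{\Hs_R}(x)\le G(x,\theta x)\,\alpha z+\sum_{y\in\Hs_0}G^-(x,y)+\beta'\sum_{\substack{u,v\in\Hs_R\\ u\sim v}}G^-(x,u)\,G(v,\theta v)\,\alpha v_d.
\]
By \eqref{eq:Gminus1}--\eqref{eq:Gminus2} and $G(v,\theta v)\le Cv_d^{2-d}$, it follows that
\[
\alpha\le C\sqrt\chi+C\alpha\Big(R^{2-d}+\sum_{j>R}j^{7/2-d}\Big)\le C\sqrt\chi+CR^{-1/2}\alpha,
\]
since $d\ge5$. For a large $R=R(d)$, this gives $\alpha\le C\sqrt\chi$. By translation, $\chi_{\Hs_0}(x)\le\alpha(x_d+R)$ for all $x\in\Hs_0$.
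\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:upper}]
Let $x=(0,z)$. By Lemma~\ref{lem:switch}(b) and the Griffiths inequalities, $\av{\sigma_x}_{B_N}^\pm\le M_\varnothing(x)$. The right-hand side is the two-point function between $x$ and $\gh$ on $V_+\cup\{\gh\}$. We apply Lemma~\ref{lem:SL} with $K'=\beta'$ on the edges within $V_+$ and $K'=0$ on the edges to $\gh$. Since $M_\varnothing(v)\le\av{\sigma_v}_{B_N}^+$, we obtain
\[
\av{\sigma_x}_{B_N}^\pm\le\sum_{u\in V_+}G_{\Hs_0}(x,u)\Big(h_u+(\beta-\beta')\sum_{v\in V_+:\,v\sim u}\av{\sigma_v}_{B_N}^+\Big),
\]
where $G_{\Hs_0}$ is taken at $\beta'$. The boundary field $h_u$ is bounded and vanishes on $B_{N-1}$. By dominated convergence, $m(z)\le2d(\beta-\beta')m_*\chi_{\Hs_0}(x)$, and Lemma~\ref{lem:half} completes the proof.
\end{proof}

\section{Absence of roughening for the quantum Ising model}\label{s:Q}

We now prove Theorem~\ref{thm:Q}, without using \ref{K1}--\ref{K4}. The observable is the magnetization of one vertical segment,
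\begin{equation}
X_\ell=\sum_{|z|\le\ell}\Sz_{(0,z)}.
\end{equation}
We show that its second moment is $O(\ell)$ under the Dobrushin boundary condition, whereas it is of order $\ell^2$ in the free state. If the profile vanished, Lemma~\ref{lem:switch} would make these two facts incompatible.

\subsection{Second-moment bounds}

\begin{shaded}
\begin{lemma}\label{lem:QIR}
Let $d,\beta,q$ be as in Theorem~\ref{thm:Q}. For $1\le\ell<N$,
\begin{equation}
\av{X_\ell^2}_{B_N}^\pm\le4+(2\ell+1)I,\qquad I=\int_{[-\pi,\pi]^{d-1}}\bigg(\frac1{\beta J\mathcal E(k)}+\sqrt{\frac q{J\mathcal E(k)}}\,\bigg)\frac{\dd k}{(2\pi)^{d-1}}<\infty,
\end{equation}
where the first term of the integrand is absent if $\beta=\infty$.
\end{lemma}
\end{shaded}

\begin{proof}
We start with finite $\beta$ and the slab of Lemma~\ref{lem:slab}, in the limit $n\uparrow\infty$. Let $H$ be its Hamiltonian, and let $A_k=|\T|^{-1/2}\sum_{|x_d|\le\ell}e^{ik\cdot x_\parallel}\Sz_x$. By \eqref{eq:slabcompare} and horizontal translation invariance,
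\begin{equation}\label{eq:Parseval}
\av{X_\ell^2}_{B_N,\varepsilon}^\pm\le\av{X_\ell^2}_L=\frac1{|\T|}\sum_k\av{A_k^*A_k}_L.
\end{equation}
Define the Duhamel function and the double commutator by
\[
b_k=\int_0^1\av{A_k^*e^{-s\beta H}A_ke^{s\beta H}}_L\,\dd s,\qquad c_k=\beta\av{[A_k^*,[H,A_k]]}_L.
\]
The Falk--Bruch inequality \cite[Section~3]{DLS} states that $\frac12\av{A_k^*A_k+A_kA_k^*}_L\le\frac12\sqrt{b_kc_k}\coth\sqrt{c_k/4b_k}$. Since $A_k$ is normal and $\coth y\le1+1/y$, it implies
\begin{equation}\label{eq:FB}
\av{A_k^*A_k}_L\le b_k+\tfrac12\sqrt{b_kc_k}.
\end{equation}

From $[\Sz,[\Sx,\Sz]]=-4\Sx$ we get $c_k\le4\beta q(2\ell+1)$. The quantity $b_k$ is the second absolute moment of the time average of $A_k$. Expanding \eqref{eq:GD} to second order, and using \eqref{eq:zero} with $\mu\le2$, we therefore obtain
\[
b_k\le\frac{2\ell+1}{\beta J\mathcal E(k)}\quad(k\ne0),\qquad\frac{b_0}{|\T|}\le(2+\gamma)^2+2(2\ell+1)^2e^{-\beta\varepsilon\gamma|\T|}.
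\]

We insert these bounds into \eqref{eq:Parseval}--\eqref{eq:FB} and let $L\uparrow\infty$. At positive temperature we keep $\beta$ fixed, and for the ground state we take $\beta=L$. In both cases $c_0/|\T|\to0$, so the mode $k=0$ contributes at most $(2+\gamma)^2$. The other modes contribute at most $(2\ell+1)I$. For the ground state, this uses $(L|\T|)^{-1}\sum_{k\ne0}\mathcal E(k)^{-1}=O(L^{-1}\log L)$, which holds for $d\ge3$. Finally, we let $\gamma\downarrow0$ and $\varepsilon\downarrow0$. The left-hand side of \eqref{eq:Parseval} is continuous in $\varepsilon$ even for $\beta=\infty$, because the ground state in $B_N$ is nondegenerate.
\end{proof}

The next lemma is Lebowitz's argument~\cite{L77}, which applies equally to the quantum model. Expectations without a subscript are infinite-volume limits.

\begin{shaded}
\begin{lemma}\label{lem:LRO}
If $J>\Jc(\beta,q)$, then $\kappa:=\inf_{x,y}\av{\Sz_x\Sz_y}^\fr>0$.
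\end{lemma}
\end{shaded}

\begin{proof}
The free energy per site (the ground-state energy per site if $\beta=\infty$) is concave in the coupling, and it is the same for the free and plus boundary conditions. Choose $J'\in(\Jc,J)$ at which it is differentiable. At $J'$, we then have $\av{\Sz_u\Sz_v}^\fr=\av{\Sz_u\Sz_v}^+$ for $u\sim v$. Lebowitz's inequality~\cite{L77} gives
\[
\av{\Sz_u\Sz_v}^+-\av{\Sz_u\Sz_v}^\fr\ge\Big|\av{\Sz_x\Sz_u}^+\av{\Sz_x\Sz_v}^\fr-\av{\Sz_x\Sz_v}^+\av{\Sz_x\Sz_u}^\fr\Big|.
\]
Thus $\av{\Sz_x\Sz_u}^\fr/\av{\Sz_x\Sz_u}^+$ does not depend on $u$, and it equals $1$ at $u=x$. The denominator is at least $m_*(J')^2>0$. By monotonicity in the coupling, $\kappa\ge m_*(J')^2$.
\end{proof}

\subsection{Proof of rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:Q}]
Suppose that $m(z)=0$ for some $z\ge1$. By Lemma~\ref{lem:profile}, $m$ then vanishes identically. We claim that
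\begin{equation}\label{eq:dominate}
\liminf_{N\uparrow\infty}\av{X_\ell^2}_{B_N}^\pm\ge\av{X_\ell^2}_{B_r}^\fr\qquad(r\ge\ell).
\end{equation}

Consider the discretized model on $B_N$ with $N>r$ and finite $\beta$. Let $\Bc$ be the product of $B_r$ with a set of consecutive time slices centered at $0$, and let $T$ be $\delta$ times the number of these slices. At time $0$, the variable $X_\ell$ is a function of $\varphi$. Lemma~\ref{lem:switch}(a) and the Griffiths inequalities give
\[
\av{X_\ell^2}_{B_N}^\pm\ge\Prob(\Cc\cap\Bc=\varnothing)\,\av{X_\ell^2}_\Bc^\fr.
\]
No site of $\Bc$ is coupled to $\gh$. If $\Cc$ meets $\Bc$, then either it contains a site of the first or last slice of $\Bc$, or some $u\in\Cc\cap\Bc$ is an endpoint of a bridge on a spatial edge. By Lemma~\ref{lem:switch}(b), a given site $u$ contributes at most $\av{\sigma_u}_{B_N}^\pm$ to the probability of the first event. A given edge at $u$ contributes at most $2\delta J\av{\sigma_u}_{B_N}^\pm$ to that of the second. Hence
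\begin{equation}\label{eq:block}
\av{X_\ell^2}_{B_N}^\pm\ge\Big(1-(2+4dJT)\sum_{x\in B_r:\,x_d>0}\av{\sigma_x}_{B_N}^\pm\Big)\av{X_\ell^2}_\Bc^\fr.
\end{equation}
The factor $2+4dJT$ does not depend on the mesh.

At positive temperature, we take all time slices, so that $T=\beta$. Letting $n\uparrow\infty$ and then $N\uparrow\infty$ in \eqref{eq:block} yields \eqref{eq:dominate}, since $m\equiv0$.

For the ground state, we fix $\tau>0$ and choose the slices so that $T\to2\tau$. We let $n\uparrow\infty$, $\beta\uparrow\infty$ and $N\uparrow\infty$, in this order. The right-hand side of \eqref{eq:block} converges to the expectation of $X_\ell^2$ in the normalized vector $e^{-\tau H_{B_r}^\fr}\Omega$, where $\Omega$ is the sum of all vectors of the $\Sz$-basis. The ground state of $H_{B_r}^\fr$ has positive entries in this basis, so letting $\tau\uparrow\infty$ proves \eqref{eq:dominate}.

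We now let $r\uparrow\infty$ in \eqref{eq:dominate}. Lemmas~\ref{lem:QIR} and \ref{lem:LRO} give
\[
\kappa(2\ell+1)^2\le\av{X_\ell^2}^\fr\le4+(2\ell+1)I
\]
for every $\ell\ge1$, which is impossible. Hence $m(z)>0$ for all $z\ge1$. Every limit point of $\av\cdot_{B_N}^\pm$ has the different magnetizations $m(1)$ and $-m(1)$ at heights $1$ and $-1$, so it is not translation invariant.
\end{proof}

\end{document}
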